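\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Total curvature of nodal sets]{Nodal sets of Laplace eigenfunctions: the sharp bound for the total curvature in the real-analytic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi_\lambda$ be a Laplace eigenfunction on a closed real-analytic Riemannian manifold. We prove that the $L^1$ norm of the second fundamental form of its nodal set is at most $C\lambda$. This follows from a local bound $CN^2$ for solutions of second order elliptic equations with analytic coefficients, where $N$ is the doubling index. Both orders of growth are sharp. No higher $L^p$ norm of the curvature, and no integral of the absolute Gauss curvature, can be bounded in terms of $N$.
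\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected real-analytic Riemannian manifold of dimension $n\ge2$. For a real function $u$ we write $Z_u$ for its zero set and $Z_u^*$ for the part of $Z_u$ where $\nabla u\ne0$. The set $Z_u^*$ is a hypersurface, and $\II$ stands for its second fundamental form. Our main result bounds the total curvature of nodal sets.

\begin{theorem}\label{eigen}
There is $C=C(M)$ such that every real function $\varphi_\lambda\not\equiv0$ with $\Delta\varphi_\lambda+\lambda\varphi_\lambda=0$ on $M$ satisfies
$$\int_{Z^*_{\varphi_\lambda}}|\II|\,d\HH^{n-1}\le C\lambda .$$
\end{theorem}

It is deduced from a local statement. Let
$$L=\sum g^{ij}\partial_i\partial_j+\sum b^i\partial_i+b$$
be an elliptic operator with real coefficients that are analytic near the closure of $B(0,2)\subset\R^n$, $n\ge3$.

\begin{theorem}\label{local}
There is $C=C(L)$ with the following property. If $u\not\equiv0$ is a real solution of $Lu=0$ in $B(0,2)$ and $\sup_{B(0,2)}|u|\le e^N\sup_{B(0,1)}|u|$ with $N\ge1$, then
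$$\int_{Z_u^*\cap B(0,1)}|\II|\,d\HH^{n-1}\le CN^2 .$$
\end{theorem}

As corollaries, parallel plane sections of $Z_u$ have $O(N^2)$ ovals on average, and in dimension three the intrinsic diameters of the components of a smooth nodal set add up to $O(\lambda)$. These corollaries and the examples showing sharpness are in Section \ref{sec:eigen}.

Donnelly and Fefferman \cite{DF} proved that the volume of $Z_{\varphi_\lambda}$ is comparable to $\sqrt\lambda$. So Theorem \ref{eigen} says that the mean of $|\II|$ over the nodal set is $O(\sqrt\lambda)$. We make no claim about $C^\infty$ metrics, for which the upper volume bound itself fails \cite{OA}.

As far as we know, the problem of estimating the curvature of nodal sets goes back to Yau's list \cite{Y}. Polynomials of degree $N$ suggest the answer. The volume of a zero set counts solutions of one equation on lines and is $O(N)$. The total curvature counts solutions of two equations on planes and is $O(N^2)$ by B\'ezout's theorem. The first count extends to analytic functions with doubling index $N$ by Jensen's formula. The second does not: see Cornalba and Shiffman \cite{CS}, or consider $x_2^2-\varepsilon\sin kx_1$ with $k$ large and $\varepsilon\to0$. Hence analyticity alone cannot give Theorem \ref{local}.

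The earlier estimates known to us average over levels or discard small oscillations. Polterovich and Sodin \cite{PS} bounded the total curvature of the curves $\{\varphi_\lambda=t\}$ on a surface after integration in $t$. The coarse B\'ezout theorems of \cite{B1,B2} count only those features that survive a perturbation of a given size. For a single nodal set, Koirala \cite{Ko} showed that the topology can be arbitrarily complicated for harmonic functions of controlled growth. We know of no earlier bound for the integral in Theorem \ref{local} by any function of $N$, even for $L=\Delta$.

The closest work concerns Lin's conjecture \cite{Lin} that $\HH^{n-2}(Z_u\setminus Z_u^*)=O(N^2)$. Naber and Valtorta \cite{NV} proved the bound $C^{N^2}$. For harmonic functions Shen and Zhuge \cite{SZ} obtained $CN^2\log^2N$ by polynomial approximation and B\'ezout's theorem on slices, and the sharp bound appears in \cite{Sh}. These results measure the places where nodal sheets cross. A small perturbation may replace a crossing by a sharp bend at an arbitrarily small scale, and Theorem \ref{local} has to add up the bends of all scales.

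Our proof is built on the idea with which Logunov \cite{Log} proved Nadirashvili's conjecture: introduce the best constant in a scale invariant inequality, and show that a ball with bad behavior contains smaller balls that would improve this constant. He takes an infimum and finds many disjoint small balls. We take a supremum and cover the uncontrolled part of the nodal set by few small balls. As in \cite{Log}, the balls come from layers of nearly constant frequency and from a count over all sequences of good and bad subdivisions. Sorting the scales by the dimension of the set of nearly homogeneous points is the quantitative stratification of Cheeger, Naber and Valtorta \cite{CNV}. On the rest of the nodal set we replace polynomial approximation by a plurisubharmonic barrier, which is the main new construction. Its use of jets is inspired by the attenuation of singularities of Kiselman \cite{Ki} and Demailly \cite{D1}.

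\section{Monotonicity of the complex frequency}
Balls in $\R^n$ are denoted by $B(x,r)$ and balls in $\C^n$ by $\BB(z,r)$. Fix a ball $\BB_*$ with real center and radius at most $1$, and assume that $u$ and the coefficients of $L$ are holomorphic near its closure. The constants $c,C,c_1,C_1,\dots$ depend only on $n$, on the ellipticity constant and on a bound for the coefficients in $\BB_*$. We write $Z$ and $Z^*$ for the parts of $Z_u$ and $Z^*_u$ in $\BB_*$; these are sets of real points. We may assume $Z\neq\emptyset$, so that $F=\nabla u$ is not identically zero.

Put
$$S(z,r)=\sup_{\BB(z,r)}|F|,\qquad m_x(t)=\log S(x,e^{-t}).$$
We call $t$ the time. By Hadamard's three circles theorem $m_x$ is convex. Hence the \emph{frequency}
$$\beta_x(t)=-m_x'(t+0)$$
is non-negative, non-increasing and right continuous in $t$.

Let $F(z+h)=\sum_kP^z_k(h)$ be the expansion into homogeneous polynomials and let $A_k(z)=\sup_{|h|\le1}|P_k^z(h)|$. Then
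\begin{equation}\label{cauchy}
\max_kA_k(z)r^k\le S(z,r)\le\sum_kA_k(z)r^k .
\end{equation}

\begin{lemma}\label{near}
If $\BB(x,4r)\subset\BB_*$, $|y-x|\le r$ and $e^{-t}\le2r$, then
$$\beta_y(t)\le3\log\frac{S(x,4r)}{S(x,r)}.$$
\end{lemma}
\begin{proof}
By monotonicity, $\beta_y(t)\log\frac32\le\log\frac{S(y,3r)}{S(y,2r)}$. It remains to use the inclusions $\BB(x,r)\subset\BB(y,2r)$ and $\BB(y,3r)\subset\BB(x,4r)$.
\end{proof}

\begin{lemma}\label{bottom}
If $\beta_x(t)\le1/2$, then $|F(x)|\ge\frac19S(x,e^{-t})$.
\end{lemma}
\begin{proof}
With $q=S(x,e^{-t})$, monotonicity and \eqref{cauchy} give
$$e^{-2}q\le S(x,e^{-t-4})\le|F(x)|+q\sum_{k\ge1}e^{-4k},$$
and $e^{-2}-(e^4-1)^{-1}>1/9$.
\end{proof}

A pair $(x,r)$ is \emph{admissible} if $x\in Z$ and $\BB(x,4r)\subset\BB_*$. Its doubling index is
$$N(x,r)=1+\log\frac{S(x,4r)}{S(x,r)}.$$

\section{A lemma on complex hyperplanes}
Apart from analyticity, the next lemma is the only consequence of the equation that we need. Its proof is the classical majorant argument for the Cauchy and Goursat problems, compare \cite[Section 9.4]{H}.

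\begin{lemma}\label{hyper}
There are $c_1\in(0,1)$ and $C_1$ such that the following holds. If $x\in Z$, $\BB(x,r)\subset\BB_*$ and $H$ is a complex hyperplane through $x$, then
$$S(x,c_1r)\le C_1\sup_{H\cap\BB(x,r)}|F|.$$
\end{lemma}
\begin{proof}
Let $\eta$ be the supremum on the right. Replace $u$ by $u(x+r\,\cdot)/r$. Since $r\le1$, the coefficients stay bounded in $\BB(0,1)$. After a real linear change of variables the principal part of $L$ at $0$ is $\Delta$, and $|F|\le C\eta$ on $H\cap\BB(0,c)$. Because $u$ is real, the same bound holds on the conjugate hyperplane $\overline H$.

Write $H=\{\xi\cdot z=0\}$ with $|\xi|=1$, where the dot product is bilinear. In linear coordinates $w_i=\xi_i\cdot z$ we have $\Delta=\sum(\xi_i\cdot\xi_j)\partial_{w_i}\partial_{w_j}$. Let $\xi_1=\xi$ and $\theta=1/(8n^2)$. We choose the other vectors and a multi-index $\gamma$ as follows.
\begin{itemize}
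\item If $|\xi\cdot\xi|\ge1/4$, let $\xi_2,\dots,\xi_n$ be $\theta$ times an orthonormal basis of the Hermitian complement of $\xi$, and let $\gamma=(2,0,\dots,0)$.
\item If $|\xi\cdot\xi|<1/4$, let $\xi_2=\bar\xi$, let $\xi_3,\dots,\xi_n$ be $\theta$ times an orthonormal basis of the Hermitian complement of $\xi,\bar\xi$, and let $\gamma=(1,1,0,\dots,0)$.
\end{itemize}
The Hermitian product of $\xi$ and $\bar\xi$ is $\xi\cdot\xi$, so in both cases the change of variables and its inverse are bounded. The coefficient of $\partial_w^\gamma$ in $\Delta$ equals $\xi\cdot\xi$ in the first case and $2$ in the second. In both cases its modulus is at least twice the sum of the moduli of the other coefficients. Thus near $0$ the equation reads
$$\partial^\gamma u=\sum_{|\alpha|\le2,\ \alpha\ne\gamma}f_\alpha\partial^\alpha u,$$
where
$$\sum_{|\alpha|=2,\ \alpha\neq\gamma}|f_\alpha(0)|\le\frac12,\qquad|\partial^\sigma f_\alpha(0)|\le C^{|\sigma|+1}|\sigma|!\,.$$

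Put $U_k=\max_{|\kappa|=k}|\partial^\kappa u(0)|/k!$, so that $U_0=0$. Let $|\kappa|=k\ge1$. If $\kappa\not\ge\gamma$, then $\partial^\kappa u$ is obtained from a first derivative of $u$ by differentiating only along $H$ or only along $\overline H$. Cauchy's inequality then gives $|\partial^\kappa u(0)|\le C^kk!\,\eta$.

If $\kappa\ge\gamma$, apply $\partial^{\kappa-\gamma}$ to the equation. For $|\alpha|=2-i$, the terms in which $s$ derivatives fall on $f_\alpha$ contribute at most
$$\binom{k-2}{s}C^{s+1}s!\,(k-s-i)!\,U_{k-s-i}\le C^{s+1}k!\,U_{k-s-i}.$$
The terms with $s=i=0$ together contribute at most $\frac12k!\,U_k$. Hence, with a larger $C$,
$$U_k\le C^k\eta+\frac12U_k+\sum_{l=1}^kC^lU_{k-l}.$$
By induction $U_k\le(8C)^k\eta$. The part of degree $k$ of the Taylor series of $u$ is bounded by $U_k(\sum|w_i|)^k$. So $|u|\le\eta$ in a complex ball of radius $c$, and Cauchy's inequality bounds $F$ in a smaller ball.
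\end{proof}

\section{Behavior near an axis}\label{sec:axis}
In Sections \ref{sec:axis}--\ref{sec:barrier} we fix an admissible pair. After a translation, a dilation and a multiplication of $u$ by a constant, this pair is $(0,1)$ and $S(0,4)=1$. The statement of Lemma \ref{hyper} is invariant under these operations. Put
$$N=N(0,1),\qquad Y=Z^*\cap B(0,1).$$
Lemma \ref{near} and the inequality $S(x,2)\ge S(0,1)\ge e^{-N}$ show that for $x\in Y$
\begin{equation}\label{start}
\beta_x(t)\le3N\quad\text{for }t\ge-\log2,\qquad-4N\le m_x(0)\le0 .
\end{equation}

Let $a$ be a sufficiently large integer. The constants of this section do not depend on $a$. A point $x\in Y$ is \emph{$a$-steady} at time $t$ if $t\ge a^5$ and
$$\beta_x(t+a^5)\ge\frac12,\qquad\beta_x(t-a^5)\le(1+a^{-3})\beta_x(t+a^5).$$
Complex rotations about such a point preserve smallness of $F$.

\begin{lemma}\label{rotate}
Let $y$ be $a$-steady at time $t$, and put $r=e^{-t}$, $\nu=\beta_y(t)$. If $|z-y|\le4nr$, $e^{-2a^3}\le\rho\le1$, and $\zeta\in\C$ has modulus $1$, then
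$$S\big(y+\zeta(z-y),\rho r/2\big)\le e^{C\nu}\big(S(z,\rho r)+e^{-a^2\nu/2}S(y,r)\big).$$
\end{lemma}
\begin{proof}
Normalize so that $y=0$, $r=1$ and $S(0,1)=1$. Put $\varepsilon=a^{-3}$ and $\ell=a^5$. For radii between $e^{-\ell}$ and $e^\ell$ the frequency differs from $\nu$ by at most $\varepsilon\nu$. Applying \eqref{cauchy} at these two radii, we get
$$A_k(0)\le e^{-(|k-\nu|-\varepsilon\nu)\ell}.$$
For $|k-\nu|>2\varepsilon\nu$ this is at most $e^{-a^2\nu/2}e^{-|k-\nu|\ell/4}$. Let $G$ be the sum of the $P^0_k$ with $|k-\nu|\le2\varepsilon\nu$. Since $\nu\ge1/2$, summation gives
\begin{equation}\label{tail}
|F-G|\le e^{C\nu-a^2\nu/2}\quad\text{in }\BB(0,10n).
\end{equation}

Fix $z'\in\BB(z,\rho/2)$. For $s\in\C$ we have $G(sz')=s^{k_0}p(s)$, where $k_0\le2\nu$ and $p$ is a vector polynomial of degree at most $4\varepsilon\nu$. If $|s-1|\le h:=\rho/(10n)$, then $sz'\in\BB(z,\rho)$. By Bernstein's inequality for the growth of a polynomial outside a disc,
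$$|G(\zeta z')|=|p(\zeta)|\le(2/h)^{4\varepsilon\nu}\max_{|s-1|\le h}|p(s)|\le e^{C\nu}\sup_{\BB(z,\rho)}|G|.$$
Here we used $\varepsilon\log(1/\rho)\le2$. Two applications of \eqref{tail} finish the proof.
\end{proof}

We say that $x\in Y$ has an \emph{$a$-axis} at time $t$ if there are points $x_0=x,x_1,\dots,x_{n-2}$ of $Y\cap B(x,e^{-t})$, all $a$-steady at time $t$, such that each $x_i$ with $i\ge1$ is at distance at least $e^{-a-t}$ from the affine span of $x_0,\dots,x_{i-1}$. The axis is the real affine span $V$ of these points. A subscript $\C$ denotes complexification.

\begin{lemma}\label{axis}
Let $x$ have an $a$-axis $V$ at time $t$, and put $r=e^{-t}$, $\nu=\beta_x(t)$. Let $z\in\C^n$ satisfy $|z-x|\le r$ and $\dist(z,V_\C)\ge e^{-a}r$. Then
\begin{equation}\label{jet}
\max_{0\le k\le\nu/a}A_k(z)r^k\ge e^{-a^2\nu}S(x,r).
\end{equation}
Moreover, $z$ is not a point of $Y$ that is $a$-steady at time $t$.
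\end{lemma}
\begin{proof}
If $y$ is $a$-steady at time $t$ and $|y-x|\le r$, then Lemma \ref{near}, used in both directions, gives
\begin{equation}\label{compare}
\nu/5\le\beta_y(t)\le5\nu .
\end{equation}
Normalize so that $x=0$, $r=1$ and $S(0,1)=1$. Then $S(y,1)\le S(0,2)\le e^\nu$ whenever $|y|\le1$.

Put $x_{n-1}=z$ and $v_i=x_i-x_{i-1}$ for $1\le i\le n-1$. Rotate $z$ about $x_{n-2}$, rotate the result about $x_{n-3}$, and continue down to $x_0$. In this way we can reach any point $\sum s_iv_i$ with all $|s_i|=1$, and the distance to the current center never exceeds $2n$. Applying Lemma \ref{rotate} at each of the $n-1$ steps and using \eqref{compare}, we obtain
\begin{equation}\label{torus}
\Big|F\Big(\sum s_iv_i\Big)\Big|\le e^{C\nu}\big(S(z,e^{-a^3})+e^{-a^2\nu/10}\big).
\end{equation}
By the maximum principle this holds whenever all $|s_i|\le1$.

Each $v_i$ has length at most $2$ and lies at distance at least $e^{-a}$ from the complex span of the previous ones. So the singular values of the matrix $(v_1,\dots,v_{n-1})$ are at most $2\sqrt n$, and their product is at least $e^{-(n-1)a}$. The least of them is therefore at least $e^{-na}$. Hence the points in \eqref{torus} cover $H\cap\BB(0,e^{-na})$, where $H$ is the complex span of the $v_i$. Monotonicity of the frequency and Lemma \ref{hyper} give
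$$(c_1e^{-na})^\nu\le S(0,c_1e^{-na})\le C_1e^{C\nu}\big(S(z,e^{-a^3})+e^{-a^2\nu/10}\big).$$
Since $a$ is large and $\nu\ge1/2$, it follows that
\begin{equation}\label{smallball}
S(z,e^{-a^3})\ge e^{-2na\nu}.
\end{equation}

Now use \eqref{cauchy} together with $A_k(z)\le S(z,1)\le e^\nu$:
$$S(z,e^{-a^3})\le2\max_{0\le k\le\nu/a}A_k(z)+2e^{\nu-a^2\nu}.$$
With \eqref{smallball} this proves \eqref{jet}. Finally, if $z$ were $a$-steady at time $t$, then \eqref{compare} would give $S(z,e^{-a^3})\le e^{\nu-a^3\nu/6}$, which contradicts \eqref{smallball}.
\end{proof}

\section{Number of scales without an axis}
Fix $a$ as above. At step $i=0,1,2,\dots$ we look at the time $ia$. A point of $Y$ has \emph{type $0$} at this step if it is not $a$-steady, \emph{type $1$} if it is $a$-steady but has no $a$-axis, and \emph{type $2$} if it has an $a$-axis.

\begin{lemma}\label{split}
There is $C_2=C_2(n)\ge1$ with the following property. Consider the points of $Y$ with a prescribed sequence of types at the steps $0,\dots,k-1$. If the sequence contains $k_0$ zeros and $k_1$ ones, then these points can be divided into at most
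$$C_2^{k+1}e^{a((n-2)k+2k_0-k_1)}$$
sets of diameter less than $e^{-ka}$.
\end{lemma}
\begin{proof}
First divide $Y$ into at most $C_2$ sets of diameter less than $1$. Let $Q\subset Y$ have diameter less than $r=e^{-ia}$, and let all its points have the same type at step $i$. We divide $Q$ into sets of diameter less than $e^{-a}r$.

For type $0$ we use $C_2e^{na}$ sets. For type $1$, fix $x_0\in Q$ and select points of $Q$ as in the definition of an axis for as long as possible. The selection stops before $x_{n-2}$ is found. So $Q$ lies within $e^{-a}r$ of an affine subspace of dimension at most $n-3$, and $C_2e^{(n-3)a}$ sets suffice. For type $2$, the last assertion of Lemma \ref{axis} places $Q$ within $e^{-a}r$ of an axis, and $C_2e^{(n-2)a}$ sets suffice. Multiplying these numbers proves the lemma.
\end{proof}

We now divide the range of the frequency into levels. Choose the integer $J$ with $3N\le2^{J-1}<6N$. For $0\le j\le J$ and $x\in Y$ put
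$$\nu_j=2^{J-1-j},\qquad t_j(x)=\min\{t\ge0:\beta_x(t)\le\nu_j\}.$$
These times are finite because $F(x)\ne0$. We have $t_0(x)=0$, $\nu_J=1/2$, and
\begin{equation}\label{depth}
m_x(t)\le-\nu_jt\quad\text{for }0\le t\le t_j(x).
\end{equation}
Let $a_0$ be a large integer constant, and put
$$a_j=a_0(j+1)^2,\qquad\delta_j=\frac{2\log(6C_2)}{a_j}\le1,\qquad s_j(x)=(1+\delta_j)t_j(x)+a_j^{10}.$$
A level $j<J$ is \emph{long} for $x$ if $t_{j+1}(x)>s_j(x)$. Outside a small set, an axis appears early in every long level.

\begin{prop}\label{cover}
If $a_0$ is large enough, there is a set $E\subset Y$ with the following properties.
\begin{itemize}
\item[(i)] $E$ is covered by countably many balls $B(y_i,r_i)$ with $y_i\in Y$, $r_i\le1/2$ and $\sum r_i^{n-2}\le1/100$.
\item[(ii)] If $x\in Y\setminus E$ and the level $j$ is long for $x$, then $x$ has an $a_j$-axis at an integer time in $[t_j(x),s_j(x)]$.
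\end{itemize}
\end{prop}
\begin{proof}
Fix $j<J$ and write $a=a_j$, $\delta=\delta_j$. For $k\ge1$, let $k_0$ and $k_1$ be the numbers of steps $i<k$ at which a point has type $0$ and type $1$. Let $E_{j,k}$ consist of the points $x\in Y$ with
$$ka+a^5\le t_{j+1}(x)\qquad\text{and}\qquad k_0+k_1>\delta k/2+4a^8 .$$
Define $E$ as the union of all the sets $E_{j,k}$.

Let $x\in E_{j,k}$. On $[0,t_{j+1}(x))$ the frequency exceeds $\nu_{j+1}\ge1/2$, and $\log\beta_x$ decreases there by at most $(j+1)\log2$. If $a^4\le i<k$ and step $i$ has type $0$, then $\log\beta_x$ decreases by more than $a^{-3}/2$ between the times $ia-a^5$ and $ia+a^5$. The intervals $(ia-a^5,ia+a^5]$ overlap with multiplicity at most $2a^4$. Therefore
$$k_0\le a^4+4a^7(j+1)\log2\le a^8 .$$
It follows that $a(2k_0-k_1)<-k\log(6C_2)-a^9$. There are $3^k$ sequences of types. By Lemma \ref{split}, $E_{j,k}$ is covered by balls of radius $e^{-ka}$ centered in $Y$, for which the sum of the radii to the power $n-2$ is at most
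$$3^kC_2^{k+1}(6C_2)^{-k}e^{-a^9}=C_22^{-k}e^{-a_j^9}.$$
Summing over $k$ and $j$ gives (i) for large $a_0$.

To prove (ii), put $i_0=\lceil t_j(x)/a\rceil$, $p=\lfloor\delta i_0+8a^8\rfloor+1$ and $k=i_0+p$. Then
$$ka+a^5\le(1+\delta)(t_j(x)+a)+8a^9+a+a^5\le s_j(x)<t_{j+1}(x).$$
Suppose that none of the steps $i_0,\dots,k-1$ has type $2$. Then
$$k_0+k_1\ge p>\tfrac12(\delta i_0+8a^8)+\tfrac12\delta p=\delta k/2+4a^8,$$
so $x\in E_{j,k}$, contrary to the assumption.
\end{proof}

For $j<J$ and $z\in\BB(0,3)$ define
$$\Phi_j(z)=\log\max_{0\le k\le\nu_j/a_j}A_k(z).$$
This is a supremum of logarithms of norms of holomorphic maps, and $e^{\Phi_j}$ is continuous. So $\Phi_j$ is plurisubharmonic. By \eqref{cauchy}, $\Phi_j\le0$.

The letter $\Pi$ will denote a two-dimensional linear subspace of $\R^n$. Probabilities refer to the rotation invariant measure on such subspaces. We say that $\Pi$ \emph{screens} a point $x\in Y$ if for every long level $j$ of $x$ there is an integer $\tau_j(x)\in[t_j(x),s_j(x)]$ such that
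\begin{equation}\label{screen}
\Phi_j(z)\ge m_x(\tau_j(x))-a_j^2\nu_j\quad\text{for }z\in x+\Pi_\C,\ |z-x|=e^{-\tau_j(x)}.
\end{equation}

\begin{lemma}\label{random}
If $a_0$ is large enough, each $x\in Y\setminus E$ is screened with probability at least $3/4$.
\end{lemma}
\begin{proof}
For a long level $j$, take the time and the axis $V$ given by Proposition \ref{cover}. The frequency at this time is at most $\nu_j$. Let $D$ be the absolute determinant of the orthogonal projection of $\Pi$ to the plane $(V-x)^\perp$. Both singular values of this projection lie in $[D,1]$. If $D\ge e^{-a_j}$, then Lemma \ref{axis} applies to every $z$ in \eqref{screen}, and \eqref{jet} implies \eqref{screen}.

The function $D^2$ is analytic on the Grassmannian and not identically zero, so $\log D$ is integrable. Its distribution does not depend on $V$. By Markov's inequality, $D<e^{-a_j}$ has probability at most $C(n)/a_j$. These numbers add up to at most $1/4$ if $a_0$ is large.
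\end{proof}

From now on $a_0$ is fixed, and constants may depend on it.

\section{A barrier with controlled growth}\label{sec:barrier}
\textbf{Heuristics.} To detect a bend of $Z$ at $x$ by Taylor approximation, one needs a degree of order $\log(1/|F(x)|)$, which is not bounded in terms of $N$. We construct instead a plurisubharmonic function that is as negative as $\log|F|$ at the chosen points and is $O(N)$ near the boundary. In each long level it follows $\Phi_j$. Only the switch from one level to the next has a cost, and these costs are summable.

Fix $\Pi$ and $y\in\Pi^\perp$ with $|y|<1$. The set $\Omega=(y+\Pi_\C)\cap\BB(0,3)$ is a ball in a copy of $\C^2$. In this section $z$ denotes a point of $\Omega$.

We will use the standard gluing principle. Let $\phi_1,\phi_2$ be plurisubharmonic in $\Omega$, and let $U\subset\Omega$ be a finite union of closed balls. If $\phi_2\le\phi_1$ on the boundary of each ball, then the function equal to $\phi_1$ on $U$ and to $\max(\phi_1,\phi_2)$ on $\Omega\setminus U$ is plurisubharmonic.

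\begin{prop}\label{barrier}
Let $X\subset Y\cap(y+\Pi)$ be a finite set of points screened by $\Pi$. There is a bounded plurisubharmonic function $\psi\le0$ on $\Omega$ such that $\psi\ge-CN$ outside $\BB(0,2)$ and
$$\psi(z)\le m_x(t_J(x))\quad\text{for }x\in X,\ |z-x|\le e^{-t_J(x)}.$$
\end{prop}
\begin{proof}
We construct plurisubharmonic functions $\psi_j\le0$ and numbers $K_j$ such that $\psi_j\ge-K_j$ outside $\BB(0,2)$ and
\begin{equation}\label{ind}
\psi_j(z)\le m_x(t)\quad\text{for }x\in X,\ 0\le t\le t_j(x),\ |z-x|\le e^{-t}.
\end{equation}
By \eqref{start} we may begin with $\psi_0=-4N$ and $K_0=4N$. Suppose that $\psi_j$ is given and $j<J$.

First we bound $\Phi_j$ from above. Let $0\le t\le t_{j+1}(x)$ and $|z-x|\le e^{-t}$. By \eqref{cauchy} with the radius $2^{-j}e^{-t}$, and by \eqref{start},
$$\log A_k(z)\le\log S\big(x,(1+2^{-j})e^{-t}\big)+k(t+j)\le m_x(t)+\nu_j+k(t+j).$$
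For $k\le\nu_j/a_j$ we have $kj\le\nu_j$. Also $kt\le-2m_x(t)/a_j$, by \eqref{depth} for the level $j+1$. Hence
\begin{equation}\label{upper}
\Phi_j(z)\le(1-2/a_j)\,m_x(t)+2\nu_j .
\end{equation}

Next we lower $\psi_j$ slightly. Put $\widetilde\psi=(1+\delta_j)\psi_j-2a_j^{10}\nu_j$. We claim that
\begin{equation}\label{lowered}
\widetilde\psi(z)\le m_x(t)-a_j^2\nu_j\quad\text{for }x\in X,\ 0\le t\le s_j(x),\ |z-x|\le e^{-t}.
\end{equation}
For $t\le t_j=t_j(x)$ this is immediate from \eqref{ind}. For $t_j\le t\le s_j(x)$ we have $\psi_j(z)\le m_x(t_j)$. The frequency is at most $\nu_j$ after the time $t_j$, so \eqref{depth} gives
$$m_x(t)\ge m_x(t_j)-\nu_j(\delta_jt_j+a_j^{10})\ge(1+\delta_j)m_x(t_j)-a_j^{10}\nu_j .$$
This proves \eqref{lowered}.

Let $U$ be the union of the balls $\{|z-x|\le e^{-\tau_j(x)}\}$ over those $x\in X$ for which the level $j$ is long. Then $U\subset\BB(0,2)$. By \eqref{screen} and \eqref{lowered}, $\widetilde\psi\le\Phi_j$ on the boundary of each of these balls. So the function $\chi$, equal to $\Phi_j$ on $U$ and to $\max(\Phi_j,\widetilde\psi)$ elsewhere, is plurisubharmonic and non-positive.

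The bound \eqref{upper} holds with $\chi$ in place of $\Phi_j$ for all $x\in X$. Indeed, if $t\le s_j(x)$, we use \eqref{lowered} and $m_x(t)\le0$. If $s_j(x)<t\le t_{j+1}(x)$, then the level is long and $z\in U$. We can therefore take
$$\psi_{j+1}=\frac{\chi-2\nu_j}{1-2/a_j},\qquad K_{j+1}=\frac{(1+\delta_j)K_j+4a_j^{10}\nu_j}{1-2/a_j}.$$

The series $\sum1/a_j$ and $\sum\delta_j$ converge, and
$$\sum_j a_j^{10}\nu_j\le6N\sum_j a_j^{10}2^{-j}\le CN.$$
Hence $K_J\le CN$. Finally, let $\psi$ be the maximum of $\psi_J$ and a negative constant smaller than all the numbers $m_x(t_J(x))$, $x\in X$.
\end{proof}

The following standard fact takes the place of B\'ezout's theorem.

\begin{lemma}\label{bezout}
Let $\phi\le0$ be plurisubharmonic in $\Omega$, with $\phi\ge-K$ outside $\BB(0,2)$. Suppose that $\phi$ is locally bounded off a finite set $X$, and that $\phi(z)=\log|z-x|+O(1)$ near each $x\in X$. Then $\#X\le CK^2$.
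\end{lemma}
\begin{proof}
We use basic properties of the Monge--Amp\`ere operator, see \cite[Chapter III]{D2}. The positive measure $(dd^c\phi)^2$ is well defined. By Demailly's comparison theorem it has the same atom at $x\in X$ as $(dd^c\log|z-x|)^2$, which we normalize to be $1$.

The functions $\phi$ and $\max(\phi,-K)$ agree outside $\BB(0,2)$. By Stokes' theorem their Monge--Amp\`ere masses in $\Omega\cap\BB(0,5/2)$ are equal. The second function is bounded by $K$ in modulus, so the Chern--Levine--Nirenberg inequality bounds its mass there by $CK^2$, uniformly in $|y|<1$.
\end{proof}

\section{Estimate of the curvature of the nodal set}
Let $\mu$ be the measure $|\II|\,d\HH^{n-1}$ on $Z^*$. The best constant for the function $u$ is
$$\K=\sup\frac{\mu(B(x,r))}{N(x,r)^2\,r^{n-2}},$$
where the supremum is over all admissible pairs. The quotient is invariant under dilations.

\begin{theorem}\label{main}
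We have $\K\le C$.
\end{theorem}

We begin by expressing $\mu$ through tangencies. Let $\nabla_\Pi u$ be the projection of $\nabla u$ to $\Pi$. If $x\in Z^*$ and $\nabla_\Pi u(x)\ne0$, let $\omega_{x,\Pi}$ be a unit vector spanning $\Pi\cap T_xZ^*$. For $y\in\Pi^\perp$ and a unit vector $\omega\in\Pi$, define
$$T(\Pi,y,\omega)=\{x\in Z\cap(y+\Pi):\ \partial_\omega u=0,\ \nabla_\Pi u\ne0,\ \partial_\omega^2u\ne0\}.$$
For every Borel set $W\subset Z^*\cap\{\nabla_\Pi u\ne0\}$,
\begin{equation}\label{crofton}
\int_{\Pi^\perp}\int_{|\omega|=1}\#\big(W\cap T(\Pi,y,\omega)\big)\,d\omega\,dy=2\int_W|\II(\omega_{x,\Pi},\omega_{x,\Pi})|\,d\HH^{n-1}.
\end{equation}
Indeed, by the area formula for the tangent direction, the inner integral is twice the total curvature of the plane curve $Z\cap(y+\Pi)$ over $W$. The curvature of this curve is $|\partial_\omega^2u|/|\nabla_\Pi u|$ with $\omega=\omega_{x,\Pi}$. The coarea factor of the projection $Z^*\to\Pi^\perp$ is $|\nabla_\Pi u|/|\nabla u|$. Their product is $|\II(\omega,\omega)|$.

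For a random $\Pi$ the direction $\omega_{x,\Pi}$ is uniformly distributed in $T_xZ^*$. A nonzero quadratic form vanishes on a null set, and the forms of norm one make up a compact set. Hence there is $c_0=c_0(n)>0$ such that for each $x\in Z^*$, with probability at least $3/4$,
\begin{equation}\label{generic}
|\nabla_\Pi u(x)|\ge c_0|\nabla u(x)|,\qquad|\II(\omega_{x,\Pi},\omega_{x,\Pi})|\ge c_0|\II_x| .
\end{equation}

\begin{lemma}\label{finite}
The number $\K$ is finite.
\end{lemma}
\begin{proof}
The points of $T(\Pi,y,\omega)$ are isolated solutions of the system $u=\partial_\omega u=0$ on $y+\Pi$. This system depends analytically on parameters in a compact set. By Gabrielov's theorem, the fibers of a compact semianalytic set under a projection have a bounded number of connected components \cite[Theorem 3.14]{BM}. So $\#T(\Pi,y,\omega)$ is bounded by a number $C_u$ depending on $u$. Averaging \eqref{crofton} over $\Pi$ and using \eqref{generic}, we get $\mu(B(x,r))\le CC_ur^{n-2}$.
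\end{proof}

We also need the volume bound of Donnelly and Fefferman \cite{DF}, see also \cite{Lin}, in its usual function theoretic form. If $f\not\equiv0$ is holomorphic in $\BB(0,4)$, real on $\R^n$, and $\sup_{\BB(0,4)}|f|\le e^N\sup_{\BB(0,2)}|f|$ with $N\ge1$, then
\begin{equation}\label{volume}
\HH^{n-1}(Z_f\cap B(0,1))\le C(n)N .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an admissible pair and normalize it as in Section \ref{sec:axis}. Call $(x,\Pi)$ \emph{good} if $x\in Y$, $|\II_x|\ge1$, the plane $\Pi$ screens $x$, and \eqref{generic} holds. Good pairs form a Borel set.

Fix $\Pi,y,\omega$, and let $X$ be the finite set of those $x\in T(\Pi,y,\omega)$ for which $(x,\Pi)$ is good. We claim that
\begin{equation}\label{count}
\#X\le CN^2 .
\end{equation}
We may assume $|y|<1$. Let $\psi$ be the barrier of Proposition \ref{barrier}, and consider the holomorphic map
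$$G=\tfrac15(u,\partial_\omega u):\Omega\to\C^2 .$$
Since $u(0)=0$ and $S(0,4)=1$, we have $|u|\le4$ in $\BB(0,4)$. So $|G|\le1$, and the first two derivatives of $G$ are bounded by $C$.

Let $x\in X$ and $q=\exp m_x(t_J(x))$. Lemma \ref{bottom} gives $|\nabla u(x)|\ge q/9$, and \eqref{depth} gives $q^2\le e^{-t_J(x)}$. Because $\partial_\omega u(x)=0$, the inequalities \eqref{generic} imply
$$25\,|\det dG(x)|=|\nabla_\Pi u(x)|\,|\partial_\omega^2u(x)|\ge c_0^2|\nabla u(x)|^2|\II_x|\ge cq^2 .$$
The least singular value of $dG(x)$ is therefore at least $cq^2$. By Taylor's formula there is a constant $c_2\in(0,1)$ such that
$$|G(z)|\ge c_2q^2|z-x|\quad\text{for }z\in\Omega,\ |z-x|\le c_2q^2 .$$
On the sphere $|z-x|=c_2q^2$ we have $\psi\le\log q$, and hence
$$\log|G|\ge4\log q+2\log c_2\ge4\psi+2\log c_2 .$$
Define $\phi=\log|G|$ on the union of the closed balls bounded by these spheres, and $\phi=\max(\log|G|,4\psi+2\log c_2)$ elsewhere in $\Omega$. By the gluing principle, $\phi$ satisfies the assumptions of Lemma \ref{bezout} with $K=CN$. This proves \eqref{count}.

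By \eqref{crofton}, \eqref{generic} and \eqref{count}, for every $\Pi$
$$\mu\{x:(x,\Pi)\text{ is good}\}\le CN^2 .$$
Let $Y'$ be the set of $x$ for which $(x,\Pi)$ is good with probability at least $1/2$. Fubini's theorem gives $\mu(Y')\le CN^2$. By Lemma \ref{random} and \eqref{generic},
$$Y\subset Y'\cup\{x\in Y:|\II_x|<1\}\cup E .$$

We have $\sup_{\BB(0,2)}|u|\ge S(0,1)\ge e^{-N}$ by Cauchy's inequality. So \eqref{volume} shows that the second set has $\mu$-measure at most $CN$.

For $E$ we use the best constant itself. The pairs $(y_i,r_i)$ of Proposition \ref{cover} are admissible, and $N(y_i,r_i)\le1+3N\log4\le6N$ by \eqref{start}. Hence
$$\sum_i\mu(B(y_i,r_i))\le36\,\K N^2\sum_ir_i^{n-2}\le\tfrac12\K N^2 .$$
Altogether,
$$\frac{\mu(B(0,1))}{N^2}\le C+\frac12\K .$$
The admissible pair was arbitrary, so $\K\le C+\frac12\K$. Since $\K$ is finite by Lemma \ref{finite}, we conclude that $\K\le2C$.
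\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\sup_{B(0,2)}|u|=1$, and assume that $u$ has a zero in $B(0,1)$. By interior analyticity estimates (see \cite{DF,Lin}) there is $r=r(L)\le1/8$ such that $u$ and the coefficients extend holomorphically to the balls $\BB(x,8r)$, $x\in B(0,1)$, and are bounded there by $C$. In particular $S(x,4r)\le C$.

At some point of $B(0,1)$ we have $|F|\ge e^{-N}/3$. If $x,x'\in B(0,1)$ and $|x-x'|\le r$, then convexity of $m_x$ gives
$$S(x',r)^2\le S(x,2r)^2\le S(x,r)S(x,4r)\le CS(x,r).$$
Following a chain of at most $2/r+1$ such steps, we obtain $S(x,r)\ge e^{-CN}$ for all $x\in B(0,1)$. Thus $N(x,r)\le CN$ for $x\in Z_u\cap B(0,1)$. Theorem \ref{main} with $\BB_*=\BB(x,4r)$ gives $\mu(B(x,r))\le CN^2$. A bounded number of these balls covers $Z_u\cap B(0,1)$.
\end{proof}

\section{The bound for eigenfunctions}\label{sec:eigen}
\begin{proof}[Proof of Theorem \ref{eigen}]
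We may assume $\lambda>0$, so that $\lambda\ge c(M)$. Choose finitely many analytic charts, each defined near the closure of $B(0,2)$, such that the images of $B(0,1/2)$ cover $M$. We use two results of \cite{DF}:
$$\sup_M|\varphi_\lambda|\le e^{C\sqrt\lambda}\sup_{B(0,1/2)}|\varphi_\lambda|\ \text{ in each chart},\qquad\HH^{n-1}(Z_{\varphi_\lambda})\le C\sqrt\lambda .$$

The function $u(x,t)=\varphi_\lambda(x)e^{\sqrt\lambda t}$ solves $(\Delta_M+\partial_t^2)u=0$. This is an equation in $n+1\ge3$ variables whose coefficients do not depend on $\lambda$. By the first inequality, Theorem \ref{local} applies in each chart with $N=C\sqrt\lambda$. Since $Z_u^*=Z^*_{\varphi_\lambda}\times\R$, the Euclidean second fundamental form $\II_0$ of $Z^*_{\varphi_\lambda}$ in the chart satisfies
$$\int_{Z^*_{\varphi_\lambda}\cap B(0,1/2)}|\II_0|\,d\HH^{n-1}\le C\lambda .$$
The Riemannian and the Euclidean Hessians of $\varphi_\lambda$ differ by $O(|\nabla\varphi_\lambda|)$. Therefore $|\II|\le C(|\II_0|+1)$, and the volume bound controls the extra term. It remains to sum over the charts.
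\end{proof}

\begin{cor}
In the setting of Theorem \ref{local}, fix a plane $\Pi$. Let $O(y)$ be the number of closed curves in $Z_u\cap(y+\Pi)\cap B(0,1)$ on which $\nabla_\Pi u\neq0$. Then $\int_{\Pi^\perp}O(y)\,dy\le CN^2$.
\end{cor}
\begin{proof}
Each such curve has total curvature at least $2\pi$. Apply \eqref{crofton} and Theorem \ref{local}.
\end{proof}

\begin{cor}
Let $\dim M=3$, and let $0$ be a regular value of $\varphi_\lambda$. Then the sum of the intrinsic diameters of the components of $Z_{\varphi_\lambda}$ is at most $C\lambda$.
\end{cor}
\begin{proof}
Embed $M$ isometrically in a Euclidean space. The mean curvature vector of $Z_{\varphi_\lambda}$ in that space has length at most $C(|\II|+1)$. By Topping's theorem \cite{T}, the intrinsic diameter of a closed connected surface in a Euclidean space is at most a constant times the integral of this length. Now use Theorem \ref{eigen} and the volume bound.
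\end{proof}

\begin{remark}
The orders $\lambda$ and $N^2$ are attained. On the flat torus $(\R/2\pi\mathbb Z)^n$ take $\cos kx_1+2\cos kx_2$, for which $\lambda=k^2$. In the $(x_1,x_2)$-plane the zero set consists of $k^2$ scaled copies of a fixed smooth curve that is not straight. So the total curvature is a positive constant times $k^2$. Multiplying by $e^{kx_3}$ gives a harmonic function with $N\le Ck$ and total curvature at least $ck^2$ in the unit ball.
\end{remark}

\begin{remark}
Stronger curvature integrals are not controlled by $N$. The harmonic functions $x_1x_2-\varepsilon$ have bounded doubling index, while $\int|\II|^p\ge c\,\varepsilon^{(1-p)/2}\to\infty$ for every $p>1$.

Next, in $\R^3$ consider the harmonic function
$$u=x_1x_2-\varepsilon e^{kx_1}\sin kx_3 .$$
For fixed $k$ and small $\varepsilon$, its doubling index is bounded by an absolute constant. Substitute $x=(0,0,l\pi/k)+k\varepsilon y$ with an integer $l$, $|l|<k/\pi$. As $\varepsilon\to0$, the function $u/(k\varepsilon)^2$ converges locally smoothly to $y_1y_2-(-1)^ly_3$. The zero set of this limit has total absolute Gauss curvature $2\pi$. Hence the lower limit of $\int_{Z_u^*\cap B(0,1)}|\det\II|\,d\HH^2$ is at least $2\pi$ times the number of such $l$, which tends to infinity with $k$. Compare \cite{Ko}.
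\end{remark}

\end{document}
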